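\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{q}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\hs}{\mathbb H^{n+1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\gm}{\mathcal G_nM}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\SO}{SO}
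\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\artanh}{artanh}

\title[Asymptotically geodesic hypersurfaces in cusped manifolds]{Closed asymptotically geodesic hypersurfaces in cusped arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Han and Jiang built asymptotically geodesic hypersurfaces in compact arithmetic hyperbolic manifolds of type I out of closed totally geodesic ones. A non-compact arithmetic hyperbolic manifold of dimension $n+1\geq5$ has no closed totally geodesic hypersurface. We prove that it nevertheless contains closed, strongly filling hypersurfaces which equidistribute and whose principal curvatures tend to zero. This answers a question of Al Assal--Lowe for these manifolds. More precisely, the limit measures of closed, connected, asymptotically geodesic hypersurfaces are exactly the $\SO(n,1)^\circ$-invariant probability measures.
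\end{abstract}

\maketitle

\section{Introduction}
Let $M=\Gamma\backslash\hs$ be an orientable hyperbolic manifold of finite volume. By a \emph{closed hypersurface} of $M$ we mean a smooth immersion of a closed, connected, orientable $n$-manifold. A sequence $S_i$ of them is \emph{asymptotically geodesic} if $\|\sff_{S_i}\|_{L^\infty}\to0$. A hypersurface $S$ is \emph{strongly filling} if any two distinct points of $\partial\hs$ are separated by the limit set of some lift of $S$. Taking tangent planes pushes the normalized volume of $S$ to a probability measure $\mu_S$ on the Grassmann bundle $\gm$. We call a measure on $\gm$ \emph{invariant} if its natural lift to the frame bundle is $\SO(n,1)^\circ$-invariant.

Al Assal--Lowe \cite[Question 2]{AL} ask whether every finite-volume $M$ of dimension at least $4$ contains closed hypersurfaces with arbitrarily small principal curvatures that are not homotopic to totally geodesic ones. Han--Jiang \cite[Theorem 1.1]{HJ} construct such hypersurfaces, strongly filling and equidistributing, when $M$ is \emph{compact} and arithmetic of type I. As they point out, their method reaches a non-compact arithmetic manifold only if it has a closed totally geodesic hypersurface, and Meyer's theorem rules this out from dimension $5$ on. We treat all of these remaining manifolds, and we determine all limit measures.

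\begin{theorem}\label{main}
Let $M$ be a non-compact arithmetic hyperbolic manifold of dimension $n+1\geq5$. Let $\mu$ be any invariant probability measure on $\gm$, for instance the Liouville measure. Then $M$ contains a sequence of closed, $\pi_1$-injective, pairwise non-commensurable hypersurfaces $S_i$ such that
\begin{enumerate}
\item the $S_i$ are strongly filling, asymptotically geodesic, and not homotopic to totally geodesic hypersurfaces;
\item $\mu_{S_i}\to\mu$ in the weak-$*$ topology.
\end{enumerate}
Conversely, for any asymptotically geodesic sequence of closed hypersurfaces $S_i$ of $M$, every weak-$*$ limit of $\mu_{S_i}$ is an invariant probability measure.
\end{theorem}

Together with \cite{HJ}, this answers the question of Al Assal--Lowe for all arithmetic manifolds of type I of dimension at least $5$. It also shows that closed hypersurfaces can concentrate along any given cusped totally geodesic hypersurface.

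\begin{cor}\label{subgroups}
Let $n\geq4$ and $\eps>0$. Every non-uniform arithmetic lattice of $\SO(n+1,1)^\circ$ has a Zariski dense, convex cocompact subgroup whose limit set is a topological $(n-1)$-sphere and which is the fundamental group of a closed Riemannian $n$-manifold with sectional curvatures in $[-1-\eps,-1+\eps]$.
\end{cor}

One feature of the compact case is not recovered. The hypersurfaces of \cite{HJ} carry hyperbolic metrics, whereas we only obtain metrics of curvature arbitrarily close to $-1$.

\subsection{Outline of the proof}
Cutting and pasting totally geodesic hypersurfaces that meet at small angles gives polyhedral hypersurfaces with small bending. They have cusps, and their cross-sections are nearly flat tori, which cannot be capped off. A cross-section that is a large, nearly round sphere can be capped off by a nearly geodesic dome. We therefore want to reassemble the tori into spheres.

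The first step, Theorem \ref{extension}, makes this a linear problem. If the walls are sparse, then any cross-sections with the correct local statistics extend over a finite cover of $M$. The second step solves the linear problem in each cusp. The statistics of nearly flat tori span a vector space $\cT$, and those of our spheres lie in a single coset of $\cT$. We reach this coset by a signed correction supported on geodesics that join two cusps. A convexity argument then gives a solution with positive coefficients. By corrugating the spheres we also prescribe how much area they carry in each direction, and this controls the limit measure.

\subsection{History and motivation}
In dimension $3$, closed nearly geodesic surfaces were constructed by Kahn--Markovi\'c \cite{KM} in closed manifolds and by Kahn--Wright \cite{KW} in cusped ones. Closed quasi-Fuchsian surfaces in cusped $3$-manifolds were obtained by cut-and-paste methods in \cite{MZ,BC2,CF}. Al Assal \cite{AA} showed that in a closed $3$-manifold every invariant probability measure is a limit of asymptotically geodesic surfaces. Asymptotic density and filling are studied in \cite{AL,Han,HJ}. In non-uniform arithmetic lattices of higher dimension, Zariski dense surface subgroups were found by Douba \cite{Dou} and by Edelman-Mu\~noz--Zshornack \cite{EZ}.

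Several of our tools are borrowed. The staircases of Section \ref{stairs} are a many-sheeted form of the cut-and-paste in \cite{HJ}. Solving linear gluing equations and then using separability to carry out the gluing is the scheme of Agol \cite{Ago}, and Lemma \ref{combination} is a convex combination theorem in the spirit of Baker--Cooper \cite{BC1}. The signed correction is modelled on the Brianchon--Gram relation for polytopes, and the iterated ridges on Nash's corrugations.

\medskip
\noindent\textbf{Outline.} Section \ref{prelim} contains background and three geometric lemmas. Section \ref{sparse} proves the extension theorem, and Section \ref{cusps} solves the linear problem. Section \ref{constructions} constructs the hypersurfaces and proves Theorem \ref{main} and Corollary \ref{subgroups}.

\section{Preliminaries}\label{prelim}
Throughout, $n\geq4$. The letter $C$ denotes constants depending only on $n$, and $\cN_t(\cdot)$ is the open $t$-neighborhood.

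\subsection{Arithmetic manifolds}\label{arith}
Up to conjugacy, a non-uniform arithmetic lattice is commensurable with $\SO(L)$ for an integral quadratic lattice $L$ of signature $(n+1,1)$; see \cite[Section 6.4]{WM} and \cite[Section 2]{EZ}. It suffices to prove Theorem \ref{main} for a finite cover, so we assume that $\Gamma<\SO(L)$ is neat.

The \emph{cusps} are the rational isotropic lines. The finite-volume totally geodesic hypersurfaces $F$ of $M$ are the images of the hyperplanes $e^\perp$, where $e\in L$ is primitive and the \emph{norm} $\ip{e,e}$ is positive. By Meyer's theorem each of them passes through a cusp; see \cite[Theorem 2.1]{CR}. The hyperplanes of norm at most $N$ form a locally finite family $\cW_N$ with finitely many $\Gamma$-orbits.

At a cusp $\xi$ we use coordinates $(z,y)\in\R^n\times(0,\infty)$ with $\xi=\infty$. The stabilizer of $\xi$ is a lattice of translations. The members of $\cW_N$ are vertical or are hemispheres of bounded radius. Regard $\xi$ as a primitive vector and write $\xi^\perp\cap L=\Z\xi\oplus L'$. The hyperplanes with normal vector in $L'$ all contain one vertical geodesic, which we call an \emph{axis} at $\xi$. Every vertical member of $\cW_N$ is parallel to a member containing the axis. The other end of the axis is also a cusp. At both ends, $\R^n$ is identified with $L'\otimes\R$, and the translation lattice spans $L'\otimes\Q$.

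We use the following theorems of Ratner \cite{Ra1,Ra2}, Shah \cite{Sh} and Mozes--Shah \cite{MS}.
\begin{enumerate}
\item[(R1)] The ergodic invariant probability measures are the Liouville measure and the measures $\mu_F$.
\item[(R2)] The image in $\gm$ of a hyperplane is dense, or is the set of tangent planes of some $F$.
\item[(R3)] If the $F_j$ are distinct, then $\mu_{F_j}$ converges to the Liouville measure.
\end{enumerate}
In particular, finite convex combinations of the $\mu_F$ are dense among the invariant probability measures.

\subsection{Nearly geodesic hypersurfaces}\label{nearly}
We recall some facts from \cite[Section 4]{ES}. Let $S$ be a closed hypersurface with principal curvatures in $[-\delta,\delta]$, where $\delta<1$. A lift $\widetilde S$ is a properly and quasi-isometrically embedded copy of $\R^n$. Hence $S$ is $\pi_1$-injective, $\pi_1(S)$ is convex cocompact, and its limit set is a topological $(n-1)$-sphere. Comparison with tangent umbilic hypersurfaces gives the following.
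\begin{enumerate}
\item[(B)] For $p\in\widetilde S$, the two open half-spaces that are orthogonal to the normal line at $p$ and at distance $\artanh\delta$ from $p$ lie on opposite sides of $\widetilde S$.
\end{enumerate}

\begin{defi}
A continuous map $f$ from an $n$-manifold to $\hs$ is \emph{$\delta$-flat} if every point $p$ has a neighborhood which $f$ maps homeomorphically onto the normal graph of a $\delta$-Lipschitz function, defined on the disc of radius $4$ about $f(p)$ in a hyperplane through $f(p)$. A map to $M$ is $\delta$-flat if its lift is.
\end{defi}

\begin{lem}\label{smoothing}
Let $S\to M$ be $\delta$-flat, with $S$ closed and connected and $\delta$ small. After replacing $S$ by a double cover if necessary, there are a closed hypersurface $S'$ with $\|\sff_{S'}\|_{L^\infty}\leq C\delta$ and a $(1+C\delta)$-bilipschitz homeomorphism $S\to S'$ that moves almost every tangent plane by at most $C\delta$ in $\gm$.
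\end{lem}
\begin{proof}
The $\frac1{10}$-neighborhoods of the local graphs fit together to an incomplete hyperbolic manifold that contains $S$ and maps to $M$ by a local isometry. We may assume that $S$ is two-sided in it. Let $v$ be the hyperbolic sine of the signed distance to $S$. Near each point of $S$ we have $|v-u|\leq C\delta$, where $u$ is the corresponding function for the hyperplane. Note that $\operatorname{Hess}u=ug$.

Convolve $v$ with a fixed smooth non-negative radial kernel of radius $\frac1{100}$. Since $u$ is an eigenfunction of the Laplacian, the kernel can be normalized to fix all such functions $u$. The convolution $\bar v$ then satisfies $\|\bar v-u\|_{C^2}\leq C\delta$. So $S'=\{\bar v=0\}$ is smooth and locally $C\delta$-close in $C^2$ to the hyperplane. Each gradient line of $\bar v$ near $S$ crosses both $S$ and $S'$ once, almost orthogonally. This gives the homeomorphism.
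\end{proof}

\subsection{Convex sets and separability}
\begin{lem}\label{combination}
There is $s_0=s_0(n)$ such that the following holds for $s\geq s_0$. Let $\cK,\cB$ be families of convex subsets of $\hs$. Suppose that every ball of radius $3s$ either lies in a member of $\cK$, or meets at most one member of $\cK$ and at most one member of $\cB$. Let $\Xi$ be the union of all the members. Then there is a family of closed convex sets at mutual distances at least $s/2$ whose union contains $\Xi$ and lies in $\cN_s(\Xi)$. This family is invariant under all isometries preserving $\Xi$.
\end{lem}
\begin{proof}
Below, $c,c_1,c_2$ depend only on $n$. Let $\Xi^+$ be the union of all segments of length at most $s$ with endpoints in $\Xi$. We claim that two points $x,x'\in\Xi^+$ with $d(x,x')\leq s$ are joined in $\Xi^+$ by a path of at most five geodesic segments. This is clear if $B(x,3s)$ lies in a member of $\cK$. Otherwise each of $x,x'$ lies in $K$, in $B$, or on a segment of length at most $s$ from $K$ to $B$, for one $K\in\cK$ and one $B\in\cB$. If there is no such segment, both points lie in $K$ or both lie in $B$. If there is one, each point is joined to $K$ by at most two segments. This proves the claim. So distinct components of $\Xi^+$ are at distance at least $s$, and $[x,x']$ lies within distance $c$ of the component containing $x$.

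Now let $x,x'$ be arbitrary points of a component $P$. Join them by a chain in $P$ with steps at most $s$, and let $h$ be its maximal distance from $[x,x']$. We can refine the chain to have steps at most $2c+1$, increasing $h$ by at most $c$. Pass to a subchain $x=x_0,\dots,x_k$ with steps in $[s/2,s/2+2c+1]$ and $d(x_k,x')\leq s/2$. Choose $z_i\in P$ within distance $c$ of the midpoint of $[x_{i-1},x_i]$. For large $s_0$, the chain $x,z_1,\dots,z_k,x'$ again has steps at most $s$. By thinness of quadrilaterals its maximal distance from $[x,x']$ is at most $\max(h-s/4+c_1,c_1)$.

Iterating, and refining once more, we find that $[x,x']$ lies uniformly close to $P$. By Carath\'eodory's theorem and thinness of simplices, the closed convex hull of $P$ lies in $\cN_{c_2}(P)$. If $s_0\geq4c_2$, these hulls form the required family.
\end{proof}

Bergeron--Haglund--Wise \cite{BHW} prove that every geometrically finite subgroup of an arithmetic lattice of type I, uniform or not, is separable. We use this as follows.

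\begin{lem}\label{separable}
Let $\Gamma'<\Gamma$ have finite index, and let $(E_a)$ be a $\Gamma'$-equivariant, locally finite, indexed family of nonempty convex sets. Let $G$ be the stabilizer of an index $a$, and let $G_0<G$ have finite index. Then some finite-index normal subgroup of $\Gamma'$ meets $G$ inside $G_0$.
\end{lem}
\begin{proof}
It is enough to show that $G$ is geometrically finite, because then $G_0$ is separable. By \cite{Bow} we must show that every limit point of $G$ is conical or bounded parabolic. Fix disjoint invariant horoballs at the cusps. By local finiteness, $G$ acts cocompactly on the part of $\overline{E_a}$ outside the open horoballs. For the same reason, the stabilizer $G_\xi$ of a cusp $\xi$ acts cocompactly on the intersection of $\overline{E_a}$ with the horosphere at $\xi$.

If a limit point $\xi$ is not a cusp, a ray to it in $\overline{E_a}$ is outside the horoballs at arbitrarily large times, so $\xi$ is conical. If $\xi$ is a cusp, the geodesics from $\xi$ to the other limit points lie in $\overline{E_a}$ and cross the horosphere. So $G_\xi$ acts cocompactly on the other limit points. Finally $G_\xi$ is infinite: otherwise $\xi$ would be an isolated limit point, hence a loxodromic fixed point.
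\end{proof}

\section{Sparse arrangements and the extension theorem}\label{sparse}
\subsection{Colors and sparse arrangements}
Fix $N$. Let $\Gamma_1<\Gamma$ be a principal congruence subgroup of level greater than $2N$. We call the $\Gamma_1$-orbits in $\cW_N$ \emph{colors} and number them $1,\dots,m$. A primitive vector is not congruent to its negative, so each color has an invariant co-orientation.

If $e^\perp,e'^\perp\in\cW_N$ meet or share a cusp, then $|\ip{e,e'}|\leq N$, so $\ip{e,e'}$ is determined by its residue. Consequently:
\begin{enumerate}
\item[(A)] The angle between two co-oriented hyperplanes that meet or share a cusp depends only on their colors. Distinct hyperplanes of one color are disjoint, and at a cusp the vertical ones are parallel and equally co-oriented.
\end{enumerate}

\begin{prop}\label{selection}
Fix a $\Gamma$-invariant family of disjoint horoballs at the cusps, and $R>0$. There are a finite-index subgroup $\Gamma'<\Gamma_1$, a $\Gamma'$-invariant subfamily $\cW\subset\cW_N$, and primes $p_1,\dots,p_m$ such that:
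\begin{enumerate}
\item a ball of radius $R$ centered outside the horoballs meets at most one member of $\cW$ of each color;
\item at every cusp, a proportion $1/p_i$ of the vertical hyperplanes of color $i$ belongs to $\cW$;
\item every cusp has an axis such that all members of $\cW_N$ containing it belong to $\cW$.
\end{enumerate}
\end{prop}
\begin{proof}
A ball as in (1) meets fewer than $b$ members of $\cW_N$, for some $b$. By cocompactness there is a principal congruence subgroup $\Gamma_2<\Gamma_1$ such that the members meeting any one such ball lie in distinct $\Gamma_2$-orbits. Number the $\Gamma_2$-orbits $1,\dots,k$.

Count with signs the hyperplanes of color $i$ crossed by a path from a base point. This defines an integer-valued function, whose value on the negative side of a hyperplane of color $i$ we call its \emph{level}. The group $\Gamma_1$ shifts these levels by a homomorphism to $\Z$. By (A), this homomorphism is nonzero on the stabilizer of each cusp at which the color $i$ occurs. Choose distinct primes $p_i>(k+1)b$, so large that it stays nonzero modulo $p_i$ on the stabilizers in $\Gamma_2$ of these cusps.

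Put a hyperplane of color $i$ in the $j$-th orbit into $\cW$ if its level is $jb$ modulo $p_i$. Let $\Gamma'<\Gamma_2$ be the subgroup preserving these residues. Levels of hyperplanes of one color that meet a ball as in (1) differ by less than $b$, which gives (1). Statement (2) holds within each orbit of the cusp stabilizer in $\Gamma_2$. The hyperplanes containing a given axis have distinct colors. By the Chinese remainder theorem, one translation in $\Gamma_2$ moves all of them into $\cW$, which gives (3).
\end{proof}

From now on the members of $\cW$ are called \emph{walls}.

\subsection{Complexes and charts}
A locally finite family of hyperplanes partitions $\hs$ into relatively open convex \emph{cells} of all dimensions. Unless we say otherwise, cells are those of $\cW$.

A \emph{complex} over an open set $U\subset\hs$ is a locally compact Hausdorff space $X$ with a proper map $X\to U$ that is a finite covering over $\sigma\cap U$ for each cell $\sigma$ and is empty over the $(n+1)$-cells. Suppose that $U$ is convex. Then these coverings are trivial. If $\tau\subset\bar\sigma$ are cells meeting $U$, the closure of a sheet over $\sigma$ contains exactly one sheet over $\tau$, and these incidences determine $X$. Hence, \emph{if $U'\subset U$ are convex open sets meeting the same cells, every isomorphism over $U'$ between two complexes over $U$ extends uniquely over $U$.}

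\begin{defi}
A \emph{chart} is a convex open set $D$ such that the set $J$ of walls meeting $D$ contains at most one wall of each color, and $D$ meets every cell of the finite arrangement $J$.

For a complex $X$, let $[X]_D$ be the formal sum of the isomorphism classes of the components of $X|_D$. A \emph{virtual complex} $Z$ assigns to each chart $D$ an integer combination $Z(D)$ of isomorphism classes of connected complexes over $D$, in a way that is $\Gamma'$-invariant and compatible with restriction to smaller charts. It is \emph{effective} if all coefficients are non-negative.
\end{defi}

If some walls meeting a chart $D$ have a common point, then they have one in $D$. A small ball around any point is a chart. The next lemma supplies large charts.

\begin{lem}\label{visible}
There is a function $\rho(r)\geq r$, depending only on $\cW_N$, such that if all members of $J\subset\cW_N$ meet $B(x,r)$, then all cells of the arrangement $J$ meet $B(x,\rho(r))$.
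\end{lem}
\begin{proof}
If $x$ is deep enough in a cusp, in terms of $r$ and $N$, then $J$ consists of vertical hyperplanes. Normalize $x=(0,1)$. They have equations $\ip{\nu_j,z}=b_j$ with $|b_j|\leq\sinh r$, where the unit vectors $\nu_j$ come from a fixed finite set. The closure of a cell contains the solution set of a linearly independent subsystem, and so it contains a point at bounded distance from $x$. The remaining points $x$ lie in a compact set modulo $\Gamma$, near which there are only finitely many $J$.
\end{proof}

At a cusp $\xi$, the vertical walls give an arrangement in $\R^n$, periodic under the stabilizer $\Lambda_\xi<\Gamma'$. We use the same terms for this arrangement. If $D\subset\R^n$ is a chart, then so is $D\times(h,\infty)$ for large $h$. Thus a virtual complex $Z$ induces a $\Lambda_\xi$-invariant assignment $Z_\xi$ on the charts of $\R^n$.

\subsection{The extension theorem}
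\begin{theorem}\label{extension}
The horoballs and the radius $R$ in Proposition \ref{selection} can be chosen so that the following holds. Let $Z$ be an effective virtual complex. Suppose that for each cusp $\xi$ we are given, $\Gamma'$-equivariantly, a complex $X_\xi$ over $\R^n$ with $[X_\xi]_D=Z_\xi(D)$ for all charts $D\subset\R^n$. Then there is a complex $X$ over $\hs$, equivariant under a finite-index subgroup $\Gamma''<\Gamma'$, such that:
\begin{enumerate}
\item $X$ equals $X_\xi\times(0,\infty)$ over the $10$-neighborhood of the horoball at $\xi$;
\item if $x$ lies on a wall and outside the horoballs, then $B(x,10)$ lies in a chart $D$ with $[X]_D=Z(D)$.
\end{enumerate}
\end{theorem}
\begin{proof}
List the nonempty sets of colors as $I_1,\dots,I_q$ in order of non-increasing size. A \emph{tuple of type $I$} is a set $J$ consisting of one wall of each color in $I$. The set $B_J(r)=\bigcap_{W\in J}\cN_r(W)$ is convex. With $\rho^j$ denoting iterates, put
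\[
t_q=\max\{s_0,\,2\rho^{m+1}(10)\},\qquad t_k=10\rho(30t_{k+1})\quad(0\leq k<q).
\]
Take closed horoballs at mutual distances at least $10t_0$ whose $t_0$-neighborhoods meet only vertical members of $\cW_N$. Take $R=t_0$.

We construct, by induction on $k$, the following data.
\begin{enumerate}
\item[(a)] A $\Gamma'$-invariant family $\cK_k$ of closed convex sets at mutual distances at least $10t_k$. Its union $K_k$ contains the horoballs and the sets $B_J(t_k)$ for all tuples $J$ of types $I_1,\dots,I_k$.
\item[(b)] A complex $X_k$ over $\cN_{t_k}(K_k)$, equivariant under a finite-index subgroup of $\Gamma'$. It equals the given products over the $t_k$-neighborhoods of the horoballs, and $[X_k]_D=Z(D)$ for every chart $D\subset\cN_{t_k}(K_k)$ of diameter at most $t_k$.
\end{enumerate}
For $k=0$ take the horoballs and the products. Condition (b) holds because a chart in the $t_0$-neighborhood of a horoball projects vertically onto a chart of $\R^n$.

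For the inductive step write $K=K_k$, $t=t_k$, $u=t_{k+1}$ and $r=30u$, so that $\rho(r)=t/10$.

\smallskip
\emph{Step 1: local models.} Let $J$ have type $I_{k+1}$ and let $x\in B_J(r)\setminus K$. Then $B(x,t)$ meets only the walls of $J$. Indeed, another wall with color in $I_{k+1}$ is excluded by Proposition \ref{selection}(1), and a wall of any other color would put $x$ in $K$ by (a).

Let $O$ be the component containing $x$ of the complement of all walls not in $J$. It is convex and contains $B(x,t)$. By Lemma \ref{visible}, both $O$ and $B(x,t/10)$ are charts, and they meet the same cells. In particular $O$ determines $J$. Put
\[
V_O=(O\cap B_J(r))\setminus K.
\]
These open sets cover $\bigcup_JB_J(r)\setminus K$. Two of them are equal or at distance more than $u$, by the first sentence of this step. Since $Z$ is effective, there is a complex $Y_O$ over $O$ of class $Z(O)$. The stabilizer of $O$ preserves colors and co-orientations, so it preserves each cell meeting $O$. It therefore acts on $Y_O$, preserving each sheet. Hence the $Y_O$ can be chosen $\Gamma'$-equivariantly.

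\smallskip
\emph{Step 2: gluing.} Consider the pairs $(O,A)$ with $A\in\cK_k$ for which $V_O\cap\cN_{t/2}(A)$ contains a point $x$. By (b), $X_k$ and $Y_O$ are isomorphic over $B(x,t/10)$. They are therefore isomorphic over the convex set $O\cap\cN_t(A)$. The set of such isomorphisms is finite, and the stabilizer of the pair in the group of (b) acts on it.

The convex sets $O\cap B_J(r)\cap\cN_t(A)$ form a locally finite family indexed by the pairs. Each contains a point outside the horoballs, so there are finitely many orbits of pairs. By Lemma \ref{separable}, we can pass to a finite-index subgroup in which the stabilizer of every pair fixes all of its isomorphisms. We can then choose one isomorphism for each pair, equivariantly.

Use these to glue $X_k|_{\cN_{t/2}(K)}$ to the complexes $Y_O|_{V_O}$. There are no triple overlaps. We obtain an equivariant complex $X'$ over
\[
U=\cN_{t/2}(K)\cup\bigcup_JB_J(r).
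\]
Let $D\subset U$ be a chart of diameter at most $u$. If $D\subset\cN_{t/2}(K)$, then $[X']_D=Z(D)$ by (b). Otherwise $D$ meets exactly one $V_O$, lies in $O$, and meets at most one $\cN_{t/2}(A)$. If it meets one, then $(O,A)$ is one of our pairs, since $D$ is connected. In either case $X'$ is isomorphic to $Y_O$ over $D$, and again $[X']_D=Z(D)$.

\smallskip
\emph{Step 3: restoring convexity.} Apply Lemma \ref{combination} with $s=20u$ to $\cK_k$ and the sets $B_J(u)$, where $J$ has type $I_{k+1}$. Its hypothesis holds: a ball of radius $60u$ that lies in no member of $\cK_k$ contains a point outside the horoballs, so Proposition \ref{selection}(1) shows that it meets at most one $B_J(u)$. The resulting family $\cK_{k+1}$ satisfies (a), and $\cN_u(K_{k+1})\subset U$. Let $X_{k+1}$ be the restriction of $X'$. This completes the induction.

\smallskip
The set $K_q$ contains all walls, so $X_q$ is a complex over all of $\hs$, and it satisfies (1). For (2), consider the balls $B(x,\rho^j(10))$ with $0\leq j\leq m+1$. Each meets at most $m$ walls, so two consecutive ones meet the same walls. The larger of these two is a chart by Lemma \ref{visible}, and (b) applies to it.
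\end{proof}

\section{Tori and spheres in the cusps}\label{cusps}
Fix a small $\eps>0$ and put $\eta=\eps^2/100$. Take $N_0$ so large that, at every cusp, the unit normals of the vertical members of $\cW_{N_0}$ are $\eps/20$-dense in the sphere. We call these normals, and the members of $\cW_{N_0}$, \emph{basic}. Take $N\geq N_0$ so large that every basic normal lies on a great circle in which the normals of vertical members of $\cW_N$ are $\eps/20$-dense. Let $\cW$ and $\Gamma'$ be as in Theorem \ref{extension}. By Proposition \ref{selection}(2), all these directions occur among the walls, and the basic ones among the basic walls.

Fix a cusp and write $\Lambda$ for its stabilizer in $\Gamma'$. A chart of $\R^n$ meets at most one wall of each color, so the diameters of these charts are bounded by some $d_0$.

A \emph{periodic graph} is a union of cells $T\subset\R^n$ that is the graph of a continuous function over a hyperplane $\nu_T^\perp$, whose stabilizer $\Lambda_T<\Lambda$ is a lattice in $\nu_T^\perp$, and whose upward face normals lie in a closed spherical cap of radius $\eps$. Every wall is one. If $T$ is a periodic graph or a compact complex, its \emph{statistic} is the function on charts
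\[
\st(T)(D)=\sum_{\lambda\in\Lambda/\Lambda_T}[T+\lambda]_D,
\]
where $\Lambda_T=0$ in the compact case. Let $\cT$ be the real span of the statistics of periodic graphs. It has finite dimension, since modulo $\Lambda$ there are only finitely many possibilities for the set of cells met by a chart.

\subsection{Staircases}\label{stairs}
A \emph{clique} is a set $I$ of colors, each with a chosen invariant co-orientation, that all occur at some cusp with normals in a closed cap of radius $\eps$. By (A), whenever walls of these colors have a common point or a common cusp, their normals there also lie in such a cap.

Counting walls of these colors with signs from a base point gives a locally constant map $\Phi$ from the complement of the walls to $\Z^I$. It satisfies $\Phi(\gamma x)=\Phi(x)+\chi(\gamma)$ for a homomorphism $\chi\colon\Gamma'\to\Z^I$. A \emph{staircase} is a nonempty proper subset $U\subset\Z^I$ that is closed under decreasing coordinates and is invariant under a finite-index subgroup of $c^\perp\cap\Z^I$, for some integer vector $c$ with positive entries. It lies between two half-spaces $\{c\cdot v\leq\mathrm{const}\}$. Let $\Omega_U$ be the closure of $\Phi^{-1}(U)$, and put
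\[
Y_U=\bigsqcup_{U'}\partial\Omega_{U'},
\]
where $U'$ runs over the distinct translates of $U$. This is a $\Gamma'$-equivariant complex over $\hs$.

\begin{lem}\label{staircase}
\leavevmode
\begin{enumerate}
\item $Y_U$ is a manifold, and $Y_U\to\hs$ is $C\eps$-flat.
\item At each cusp, $[Y_U]_\xi$ is a finite sum of statistics of periodic graphs.
\item Every periodic graph occurs in such a sum, for some clique and some staircase.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Near a point, $\Phi$ is non-decreasing in every direction that is positively transverse to the walls of the clique through that point. So $\partial\Omega_U$ is locally a Lipschitz graph in any such direction.

Let $p\in\partial\Omega_U$ lie on a face with Lorentzian unit normal $e_0$, and put $u=\ip{e_0,\cdot}$. On a face with unit normal $e$, the tangential gradient of $u$ has squared length $1+u^2-\ip{e_0,e}^2$. If the two walls cross, then $\ip{e_0,e}\geq\cos2\eps$, and otherwise $|\ip{e_0,e}|\geq1$. So this gradient has length at most $|u|+2\eps$. By Gronwall's inequality, $u$ and its tangential gradient are at most $C\eps$ on the intrinsic ball of radius $9$ about $p$. On this ball the projection to $e_0^\perp$ is thus a local $(1+C\eps)$-bilipschitz homeomorphism. Lifting the disc of radius $4$ gives the required graph.

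(2) Suppose that some color of $I$ occurs at the cusp, as otherwise the sum is empty. High in the cusp, $\Phi$ is a function on $\R^n$ at bounded distance from the linear extension of $\chi|_\Lambda$. The $i$-th coordinate of this extension is a positive multiple of $\ip{\nu_i,\cdot}$ if the color $i$ occurs there with normal $\nu_i$, and is zero otherwise. Hence $c\cdot\chi=\ip{\nu,\cdot}$ is a nonzero rational form, with $\nu$ in the cone spanned by the $\nu_i$. Each $\partial\Omega_{U'}$ therefore gives a periodic graph over $\nu^\perp$, and there are finitely many $U'$ modulo $\chi(\Lambda)$.

(3) Let $\Omega$ be the region below $T$, and let $I$ consist of the colors of the faces of $T$, co-oriented upward. We only consider points of $\R^n$ off the walls. If $z\in\Omega$ and $\Phi(z')\leq\Phi(z)$ coordinatewise, then $z'\in\Omega$, because the segment from $z$ to $z'$ crosses no wall of $I$ upward.

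By the divergence theorem, $\nu_T$ is a combination of all the face normals with positive coefficients. So there is a positive integer vector $c$ such that $c\cdot\chi$ is a positive multiple of $\ip{\nu_T,\cdot}$ on $\R^n$. Choose a rational complement to $\chi(\nu_T^\perp)$ in $c^\perp$, and a lattice $\Theta\subset\Z^I$ spanning it. The set
\[
U=\{v\in\Z^I: v\leq\Phi(z)+\theta\text{ for some }z\in\Omega,\ \theta\in\Theta\}
\]
is a staircase. Suppose that $\Phi(z')\leq\Phi(z)+\theta$ with $z\in\Omega$ and $z'\notin\Omega$. The function $c\cdot\Phi$ is bounded above on $\Omega$ and below off $\Omega$. So the non-negative vector $\Phi(z)+\theta-\Phi(z')$ is bounded. Thus $\theta$ is at bounded distance from $\chi(\R^n)$, which meets the complement trivially, and so $\theta$ is bounded. If $\Theta$ is sparse enough, this forces $\theta=0$, contrary to the previous paragraph. Hence $\Omega_U$ has cross-section $\Omega$ in this cusp.
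\end{proof}

\subsection{Decorated spheres}
A \emph{bump} on a co-oriented hyperplane $W\subset\R^n$ is the graph of a compactly supported piecewise linear function $g\geq0$ on $W$ whose upward normals, including that of $W$, lie in a closed cap of radius $\eps$. Its \emph{size} is the diameter of the support of $g$. Suppose that $W$ is a wall and the graph is a union of cells. Then
\begin{equation}\label{bump}
\beta(g)=\sum_{\lambda\in\Lambda}\bigl([\operatorname{graph}g+\lambda]-[W+\lambda]\bigr)\in\cT .
\end{equation}
Indeed, repeating the bump along a sparse sublattice of $\Lambda_W$ gives a periodic graph whose statistic is $\beta(g)$ plus a multiple of $\st(W)$.

A convex polytope $P\subset\R^n$ is \emph{round of radius $r$} if $B(0,r)\subset P\subset B(0,(1+\eta)r)$.

\begin{lem}\label{coset}
The statistics $\st(\partial P)$ of all sufficiently large round polytopes bounded by walls lie in one coset $\cA$ of $\cT$.
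\end{lem}
\begin{proof}
Such polytopes exist for every large radius, by the density of the basic normals. So it suffices to compare two of radii $r\leq r'\leq(1+\eta)r$. Their intersection is obtained from each by successive cuts $P\mapsto P'=P\cap H$, where $H=\{\ip{\nu,z}\leq h\}$ is bounded by a wall, $h\geq r$, and $B(0,r)\subset P\subset B(0,(1+3\eta)r)$.

Choose a half-space $H_0=\{\ip{\nu,z}\leq h_0\}$ bounded by a wall, with $(1-2\eta)r\leq h_0\leq(1-\eta)r$. Outside $H_0$, all normals of $P$ and $P'$ are within angle $2\arccos(1-5\eta)<\eps$ of $\nu$. So $\partial(P\cup H_0)$ and $\partial(P'\cup H_0)$ are bumps $g,g'$ on $\partial H_0$. If $\eta r>d_0$, every chart lies in the interior of $H$ or misses $H_0$. In both cases
\[
[\partial P]-[\partial P']=[\operatorname{graph}g]-[\operatorname{graph}g']
\]
on that chart. Thus $\st(\partial P)-\st(\partial P')=\beta(g)-\beta(g')\in\cT$.
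\end{proof}

\begin{defi}\label{decorated}
A \emph{decorated sphere} is obtained from the boundary of a round polytope by successively replacing finitely many flat pieces by outward bumps. Each bump sits on a face of its \emph{parent}, which is the polytope or an earlier bump. If its size is $d$, then the $e^{30}d$-neighborhood of its support in its hyperplane must lie in that face. Bumps on the same face must have disjoint supports. We do not require the result to be embedded.

Fix a large $r_0>d_0$. A decorated sphere is \emph{admissible} if the boundary of the polytope and the bumps are unions of cells, the radius and all sizes are at least $r_0$, and supports on the same face are more than $d_0$ apart.
\end{defi}

Attaching a bump $g$ adds $\beta(g)$ to the statistic. By \eqref{bump} and Lemma \ref{coset}, \emph{every admissible sphere has its statistic in $\cA$.}

\begin{lem}\label{directions}
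For each periodic graph $T$ there is a non-negative combination $f_T$ of statistics of basic walls with the following property. Let $\cR\subset\cT$ be the convex cone generated by the statistics of basic walls and the vectors $\st(T)+f_T$. Then, for any $r_0$, every element of $\cR$ is a limit of vectors $c_j\st(\Sigma_j)$, with $\Sigma_j$ admissible and $c_j\to0^+$.
\end{lem}
\begin{proof}
\emph{Templates.} Consider a decorated sphere whose bumps are the upper boundaries of convex polytopes, and which satisfies the conditions of Definition \ref{decorated} with room to spare. Label each face by a wall parallel to it. On a bump without children we also allow one face to be labelled by a periodic graph $T$, provided that its normal is $\nu_T$ and the normals of $T$ lie in the cap of that bump.

Dilate by a large $r$. Replace the half-space defining each face by the region below a $\Lambda$-translate of its label at bounded distance. The result $\Sigma_r$ is admissible. Charts near the faces of dimension $n-2$ contribute $O(r^{n-2})$ to its statistic. Therefore
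\begin{equation}\label{template}
r^{1-n}\st(\Sigma_r)\longrightarrow\sum_{\text{faces}}(\text{area not covered by bumps})\cdot\frac{\st(T)}{\operatorname{covol}\Lambda_T},
\end{equation}
where $T$ is the label of the face. It remains to design templates.

\smallskip
\emph{Basic directions.} Let $\nu_0$ be a basic normal. Choose wall normals $\nu_0,\nu_1,\dots,\nu_k=-\nu_0$ along half of a great circle, with consecutive angles at most $\eps/10$. For $0<j<k$ write $\nu_j=a_j\nu_{j-1}+b_j\nu_{j+1}$ with $a_j,b_j>0$. The inequalities
\[
\ip{\nu_j,z}\geq0,\qquad\ip{\nu_{j\pm1},z}\leq1,\qquad\ip{\nu,z}\leq h\ \text{ for basic $\nu$ within $\eps$ of $\nu_j$}
\]
define a bump, which for large $h$ is a long ridge. Per unit area of its base, its two long faces have areas tending to $a_j$ and $b_j$ as $h\to\infty$, and the other faces have area tending to $0$.

By the Vitali covering theorem, finitely many small homothetic ridges, placed as in Definition \ref{decorated}, cover all but an arbitrarily small part of any face with normal $\nu_j$. Start with a convex piece of a face with normal $\nu_1$, and repeat this operation on all new faces with normals $\nu_1,\dots,\nu_{k-1}$. Up to errors that are arbitrarily small for a given number of rounds, the sum $\sum_j\area_j\,\nu_j$ is conserved, where $\area_j$ is the uncovered area with normal $\nu_j$. Its component orthogonal to $\nu_0$ shows that $\sum_{0<j<k}\area_j$ stays bounded above and bounded away from $0$. A definite part of this area reaches $\nu_0$ or $\nu_k$ in every $k$ rounds. So the area with normal $\pm\nu_0$ becomes arbitrarily large, while all other area stays bounded. Shrinking the whole configuration by a homothety, we can give the former area any prescribed value.

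Do this for all basic normals, on disjoint pieces of the polytope $\{\ip{\nu,z}\leq1\text{ for all wall normals }\nu\}$. Each individual face has bounded area. So, as the total area grows, we can distribute labels in any proportions, and \eqref{template} approximates every non-negative combination of statistics of basic walls, up to scale.

\smallskip
\emph{Periodic graphs.} Given $T$, take a cap of radius $\eps$ containing its normals, and a basic normal $\nu_0$ within $\eps/20$ of the center. The polyhedron
\[
\{\ip{\nu_0,z}\geq0,\ \ip{\nu,z}\leq1\text{ for all basic $\nu$ in the cap}\}
\]
is bounded. Cut it through its interior by a half-space with outer normal $\nu_T$. Label the new face by $T$ and the other upper faces by basic walls. The contribution of this bump to \eqref{template} is a positive multiple of a vector $\st(T)+f_T$, which defines $f_T$. The antipodal bump, labelled by $T$ with the opposite co-orientation, contributes the same vector. Small copies of these bumps almost cover any chosen portion of the faces with normal $\pm\nu_0$ produced above. This can be done for finitely many $T$ at once, and the lemma follows.
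\end{proof}

\begin{prop}\label{positive}
Let $v$ be an interior point of $\cR$ in $\cT$, let $w\in\cA$, and let $\delta>0$. For all large $t$, the vector $w+tv$ is a convex combination of statistics of admissible spheres, each of which makes an angle less than $\delta$ with $v$.
\end{prop}
Here angles are measured with any fixed inner product on the span of $\cA$.
\begin{proof}
Let $\mathcal C\subset\cA$ be the convex hull of these statistics. By Lemma \ref{directions}, all vectors of $\cT$ near $v$ are recession directions of $\overline{\mathcal C}$. For $w_0\in\mathcal C$ we have $w+tv=w_0+t\bigl(v+(w-w_0)/t\bigr)$. For large $t$ this point lies in the interior of $\overline{\mathcal C}$ in $\cA$, which is contained in $\mathcal C$.
\end{proof}

\subsection{A virtual complex supported on axes}
Staircases only produce elements of $\cT$. We now produce elements of $\cA$.

Let $\ell$ be an axis as in Proposition \ref{selection}(3). In its normal space $L'\otimes\R$ choose a rational polytope $Q$ with $B(0,1)\subset Q\subset B(0,1+\eta/2)$, whose facets are parallel to walls containing $\ell$. For a nonempty face $E$ of $Q$, including $E=Q$, let $Q_E$ be the tangent cone of $Q$ along $E$, translated to the origin. We use the same symbol for the corresponding intersection of half-spaces of $\hs$, whose walls contain $\ell$. For a chart $D$ put
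\[
\kappa_\ell(D)=\sum_E(-1)^{\dim E}[\partial Q_E]_D .
\]

\begin{lem}\label{kappa}
\leavevmode
\begin{enumerate}
\item $\kappa_\ell(D)=0$ if $D$ misses $\ell$.
\item At either end of $\ell$, the sum of the $\Lambda$-translates of $\kappa_\ell$ lies in the coset $\cA$ of that cusp.
\end{enumerate}
\end{lem}
\begin{proof}
Call a combination over a chart $D$ \emph{conical} if it involves only classes $[\partial K]_D$, where $K$ is a full-dimensional intersection of half-spaces whose walls have a common point in $D$. A conical combination whose germ at every point of $D$ vanishes is zero. To see this, take among the distinct sets $\partial K$ that occur one whose apex, the intersection of its walls, has the smallest dimension. At a point of this apex in $D$, no other term has the same germ. The combination $\kappa_\ell(D)$ is conical, since only walls meeting $D$ matter, and these have a common point in $D$.

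(1) Consider a point with projection $z\neq0$ to the normal space. There, the germ of $\partial Q_E$ is empty, or is the germ of $\partial Q_G$ for the proper face $G\supset E$ such that $z$ lies in the relative interior of the tangent cone of $G$ along $E$. Fix such a $G$, of dimension $k$. The faces $E$ that give $G$ are $G$ itself and the proper faces of $G$ from whose relative interiors the direction $z$ points into the relative interior of $G$. Projected along $z$, these relative interiors partition an open polytope of dimension $k-1$. By additivity of the Euler characteristic with compact supports, the signs add up to $(-1)^k+(-1)^{k-1}=0$. So all germs off $\ell$ vanish.

(2) Let $z_0\in\R^n$ be the foot of $\ell$. Rescale $Q$ to have vertices in $\Lambda$. For large integers $t$, the polytope $P_t=z_0+tQ$ is round and bounded by walls. If a chart meets $P_t$ and $t$ is large, the facet hyperplanes that it meets have a common point, because its diameter is at most $d_0$. So $\st(\partial P_t)$ is conical on every chart. Its germ at $z$ is
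\[
\sum_G\#\bigl((z-z_0+\Lambda)\cap\operatorname{relint}(tG)\bigr)\,[z+\partial Q_G].
\]

McMullen's theorem \cite{McM} (see also \cite[Theorem 2.1]{JS}) states that if $\varphi$ is a $\Lambda$-invariant valuation on polytopes with vertices in $\Lambda$, then $\varphi(tG)$ is a polynomial of degree at most $\dim G$ in the integer $t\geq0$. Apply it to $\varphi(G)=\#((z-z_0+\Lambda)\cap G)$. By inclusion--exclusion over the faces, the coefficient above is a polynomial in $t\geq1$. Its constant term is $(-1)^{\dim G}$ if $z\in z_0+\Lambda$, and $0$ otherwise. By (1), the constant term of the germ is therefore the germ of $\sum_{\lambda}\kappa_{\lambda\ell}$.

Take distinct large integers $t_0,\dots,t_n$ and numbers $a_j$ with $p(0)=\sum_ja_jp(t_j)$ for all polynomials $p$ of degree at most $n$. Then
\[
\sum_{\lambda\in\Lambda}\kappa_{\lambda\ell}=\sum_ja_j\st(\partial P_{t_j}),
\]
because both sides are conical and have the same germs. Since $\sum_ja_j=1$, this lies in $\cA$.
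\end{proof}

Choose one pair $(\ell,Q)$ for each $\Gamma'$-orbit of cusps, and let $\kappa$ be the sum of the $\Gamma'$-translates of all the $\kappa_\ell$. By Lemma \ref{kappa}, $\kappa$ is a virtual complex, and at each cusp $\kappa_\xi$ is a positive integer multiple of an element of $\cA$.

\section{Constructions}\label{constructions}
Let $\mu$ be an invariant probability measure and let $\eps>0$ be small. By Section \ref{arith}, $\mu$ is close to a finite combination of measures $\mu_F$. Enlarge $N_0$ so that these hypersurfaces are basic and any two cusps of $M$ lie on a common basic hypersurface. Perturbing the weights, we obtain a probability measure $\mu_0$, as close to $\mu$ as we like, that is proportional to
\[
\sum_{F\text{ basic}}b_F\operatorname{vol}_F,\qquad b_F\in\Z_{>0}.
\]
Now choose $N$, $\cW$ and $\Gamma'$ as in Section \ref{cusps}, and put $M'=\Gamma'\backslash\hs$.

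\subsection{A hypersurface with spherical ends}
Let $Y^0$ be the disjoint union of the basic walls, where a wall of color $i$ lying over $F$ is taken $p_ib_F$ times. Let $Y^1$ be a finite disjoint union of staircase complexes with two properties.
\begin{enumerate}
\item[(i)] At each cusp, the statistics of the periodic graphs occurring in $Y^1$ span $\cT$. This is possible by Lemma \ref{staircase}(3).
\item[(ii)] For each chosen pair $(\ell,Q)$ and each proper face $E$ of $Q$, it includes a separate copy of $Y_U$, where $I$ is the clique of the outward co-oriented facets containing $E$ and $U=\{\sum_iv_i\leq0\}$.
\end{enumerate}
If a chart $D$ meets $\ell$, then $\partial Q_E\cap D$ is a component of the complex in (ii) over $D$, because $D$ meets only one wall of each color in $I$. For the same reason $D$ meets no other $\Gamma'$-translate of $\ell$. Hence $\kappa+[Y^1]$ is effective, and it involves only components of $Y^1$.

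Let $k$ be a large integer and put $Y=kY^0\sqcup Y^1$. At a cusp write $[Y^1]_\xi=\sum_ja_j\st(T_j)$ with $a_j>0$. All basic walls through the cusp occur in $Y^0$. So, for large $k$,
\[
k[Y^0]_\xi+\sum_ja_j'\st(T_j)\in\cR\qquad\text{whenever }0\leq a_j'\leq2a_j .
\]
By (i), $[Y]_\xi$ is an interior point of $\cR$.

Apply Proposition \ref{positive} at each of the finitely many cusps of $M'$, with $\delta=1/k$ and $r_0\geq k$. For a large integer $t$, each $\kappa_\xi+t[Y]_\xi$ is a non-negative combination of statistics of admissible spheres. All these vectors are integral, so the coefficients can be taken rational. Let $a$ be a common denominator and put
\[
Z=a(\kappa+t[Y]).
\]
Then $Z$ is effective, and $Z_\xi$ is the class of a disjoint union $X_\xi$ of finitely many $\Lambda$-orbits of admissible spheres.

Theorem \ref{extension} gives a $\Gamma''$-equivariant complex $X$. Over a ball as in part (2) of that theorem, $X$ is a union of components of walls and staircase complexes. By Lemma \ref{staircase}(1), $X$ is a manifold and is $C\eps$-flat at all points outside the horoballs. The quotient $\Gamma''\backslash X$ is compact apart from finitely many ends, each a vertical cylinder over an admissible sphere.

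\subsection{Choice of a component}
\begin{lem}\label{component}
For each large $k$ there is a component $S_k^0$ of $\Gamma''\backslash X$ such that $\mu_{S_k^0}\to\mu_0$ as $k\to\infty$.
\end{lem}
\begin{proof}
There are finitely many cells in $M'$, and they do not depend on $k$. Define the \emph{defect} of a component to be its total degree over the $n$-cells that are not in basic walls, plus the total degree of its bending locus over the $(n-1)$-cells. Since $\kappa$ is supported on geodesics, $X$ has the same germs as $atY$ along cells of these dimensions. So only $Y^1$ contributes to the defect, and the total defect is $O(1/k)$ times the total volume. Choose a component $S_k^0$ whose defect is $O(1/k)$ times its own volume.

Divide the degrees of $S_k^0$ over the $n$-cells of $M'$ by its volume, and pass to any subsequential limit. The limit vanishes off the basic walls. It is constant along each basic wall, since the jump of the degree across an $(n-1)$-cell is bounded by the defect. So it equals the multiplicity of $Y^0$ times a function $\theta$ on the basic walls. The statistic of each sphere makes an angle at most $1/k$ with $[Y]_\xi$, whose direction tends to that of $[Y^0]_\xi$. Hence $\theta$ takes the same value on walls that share a cusp.

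It follows that the limit measure on $\gm$ is $\sum_Fc_F\,\mu_0|_F$ for some constants $c_F$. By Proposition \ref{selection}(2), the part of $Y^0$ in each cusp of $M'$ projects to a multiple of the part of $\mu_0$ in the corresponding cusp of $M$. So $c_F=c_{F'}$ whenever $F$ and $F'$ enter a common cusp of $M$. Every $F$ enters a cusp, and any two cusps lie on a common basic hypersurface. Thus all $c_F$ are equal, and the limit is $\mu_0$.
\end{proof}

\subsection{Capping the ends}
\begin{lem}\label{cap}
Let $\Sigma$ be an admissible sphere. The part of $\Sigma\times(0,\infty)$ above height $\eps r_0$ can be replaced by a compact disc, lying above that height, so that the result is $C\eps$-flat. The disc has volume at most $C_\eps r_0^{1-n}\area(\Sigma)$, where $C_\eps$ depends only on $n$ and $\eps$.
\end{lem}
\begin{proof}
Let $\psi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$, and be linear in between. First ignore the bumps. Write the boundary of the round polytope of radius $r$ as $\{h(\theta)\theta:|\theta|=1\}$. The function $\log(h/r)$ takes values in $[0,\eta]$ and is $C\eps$-Lipschitz. In the polar coordinates $(z,y)=e^s(\theta\cos\alpha,\sin\alpha)$, the cylinder is $s=\log h(\theta)-\log\cos\alpha$. Replace it by
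\[
s=\log r+\psi(8\alpha/\pi)\log\frac{h(\theta)}r-\log\cos\bigl(\min(\alpha,\eps)\bigr),\qquad0<\alpha\leq\frac\pi2 .
\]
This agrees with the cylinder below height $\eps r$. The right side is $C\eps$-Lipschitz on the unit hemisphere. The hyperbolic metric is $(ds^2+g_{\mathrm{round}})/\sin^2\alpha$, and the level sets of $s$ are hyperplanes. So the new hypersurface is $C\eps$-flat.

Now restore the bumps, replacing a bump $g$ of size $d$ by $\psi(y/d)g$ at height $y$. This is a $C\eps$-Lipschitz function of $(z,y)$ in the Euclidean metric. By Definition \ref{decorated}, its parent is unmodified up to height $e^{29}d$. For the polytope this holds because its facets have diameter less than $\eps r$. So each bump disappears before its parent begins to move.

Consider an intrinsic ball of radius $8$ that contains a point displaced by some bump. Choose such a bump of the latest generation, and let $d$ be its size. The ball lies below height $2e^{16}d$ and over the $e^{20}d$-neighborhood of the support. There the parent is a vertical hyperplane, and the hypersurface is the graph over it of a sum of damped bumps with disjoint supports. Comparing with a parallel vertical hyperplane shows that it is $C\eps$-flat at the center of the ball.

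Damping does not increase the area of a horizontal slice. So the volume between heights $\eps r_0$ and $\eps r$ is at most $C(\eps r_0)^{1-n}\area(\Sigma)$. The volume above height $\eps r$ is at most $C_\eps$, and $\area(\Sigma)\geq r_0^{n-1}/C$.
\end{proof}

Cap all ends of $S_k^0$ in this way. The horoballs do not depend on $k$, while $r_0\geq k$. So for large $k$ the caps lie deep inside the horoballs, and the volume removed or added is an arbitrarily small fraction of the volume of the ends. By Theorem \ref{extension}(1), we obtain a $C\eps$-flat map of a closed connected manifold to $M$. By Lemma \ref{component}, its measure is as close to $\mu_0$ as we like. Apply Lemma \ref{smoothing}, and let $\eps\to0$ and $\mu_0\to\mu$. This proves the following.

\begin{prop}\label{existence}
There is an asymptotically geodesic sequence of closed hypersurfaces $S_i$ of $M$ with $\mu_{S_i}\to\mu$.\qed
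\end{prop}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{subgroups}}
By Proposition \ref{existence}, it remains to establish the other assertions of Theorem \ref{main}, after passing to a subsequence, for an arbitrary asymptotically geodesic sequence $S_i$ of closed hypersurfaces. We may assume that their principal curvatures are bounded by $\delta_i<1$ with $\delta_i\to0$. Then the $S_i$ are $\pi_1$-injective by Section \ref{nearly}.

\smallskip
\emph{Limit measures.} Extend the heights $y$ in the cusps to a smooth, positive, proper function on $M$. In a cusp, $\operatorname{Hess}y=-yg+2y^{-1}dy^2$, so
\[
\Delta_{S_i}y\leq-(n-2-n\delta_i)y .
\]
For large $i$ we therefore have $\Delta_{S_i}y\leq-y+c$ everywhere on $S_i$, with $c$ independent of $i$. Integration gives $\int y\,d\mu_{S_i}\leq c$, so no mass escapes. The frame flow of $S_i$ preserves the lift of $\mu_{S_i}$, and for times in $[0,1]$ it is $C\delta_i$-close to the frame flow of $M$. So the lift of any limit is invariant under the frame flow and under $\SO(n)$. These generate $\SO(n,1)^\circ$, which proves the converse statement.

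\smallskip
\emph{Homotopy and commensurability.} Since $M$ has no closed totally geodesic hypersurface, $S_i$ is not homotopic to one, and the limit set of $\widetilde S_i$ is not contained in a round $(n-1)$-sphere. Its convex hull therefore has positive inradius. By (B), this inradius is at most $\artanh\delta_i$. It is an invariant of the commensurability class, so a subsequence is pairwise non-commensurable.

\smallskip
\emph{Strong filling.} We follow the density argument of \cite{AL,Han,HJ}, with a different treatment of the cusps. Pass to a subsequence along which the sets of tangent planes of the $S_i$ converge, in the Hausdorff sense on compact sets, to a closed set $\mathcal X\subset\gm$. This set is nonempty and is a union of images of hyperplanes.

Suppose that $\mathcal X\neq\gm$. By (R2) and (R3), it comes from finitely many finite-volume totally geodesic hypersurfaces. Choose a cusp that one of them enters, and a horosphere there so high that all their lifts meeting it are vertical. Choose a horizontal unit vector $\omega$ that is normal to none of these lifts. For large $i$, some lift $\widetilde S_i$ meets the horosphere. The intersection is compact, because a cusp of $\Gamma$ is not a limit point of a convex cocompact subgroup. At a point of the intersection where $\ip{\omega,z}$ is maximal, the normal of $\widetilde S_i$ lies in the span of $\omega$ and the vertical direction. Modulo the cusp stabilizer, these tangent planes subconverge to an element of $\mathcal X$. That element is vertical, so its normal is $\pm\omega$, a contradiction. Hence $\mathcal X=\gm$.

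Every complete geodesic of $M$ meets a fixed compact set. So for large $i$, every geodesic of $\hs$ is crossed almost orthogonally by a lift of $S_i$. By (B), the limit set of that lift separates the endpoints of the geodesic. This completes the proof of Theorem \ref{main}.\qed

\smallskip
For Corollary \ref{subgroups}, pass to a torsion-free subgroup of finite index and take $\pi_1(S_i)$ with $i$ large. The curvature bounds follow from the Gauss equation. The subgroup is convex cocompact with spherical limit set by Section \ref{nearly}. It is Zariski dense because its limit set lies in no round $(n-1)$-sphere.\qed

\subsection{Further questions}
\begin{q}
Can the hypersurfaces in Theorem \ref{main} be chosen to admit hyperbolic metrics? In particular, does $\SO(n+1,1;\Z)$ contain, for every $n$, a subgroup isomorphic to a cocompact lattice of $\SO(n,1)^\circ$?
\end{q}

\begin{q}
Our construction needs many finite-volume totally geodesic hypersurfaces, so it does not settle the question of Al Assal--Lowe in general. Do the arithmetic manifolds of dimension at least $5$ that are not of type I contain asymptotically geodesic hypersurfaces?
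\end{q}

\end{document}
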